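# Equations of moduli spaces of rank two bundles, and Coble quartics in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the degrees of the equations of the moduli spaces of rank two bundles with fixed determinant on an arbitrary smooth curve. For odd determinant the coordinate ring is Koszul. For trivial determinant the relations have degree at most four, so that the ideal in $|2\Theta|$ is generated by cubics and quartics when no theta-null vanishes. For a general curve we give generators in closed form. We deduce that for a general curve of any genus $g\ge4$, the moduli space is the common singular scheme of an explicit family of Heisenberg invariant quartics.

## 1. Introduction

Let $C$ be a smooth projective complex curve of genus $g\ge2$, and let $SU_C(2,\Lambda)$ be the moduli space of semistable rank two bundles with determinant $\Lambda$. In low genus its equations are classical. For $g=2$ and $\deg\Lambda$ odd, it is an intersection of two quadrics [N]. For a plane quartic, $SU_C(2)=SU_C(2,\mathcal O_C)$ is the Coble quartic [NR]. In genus four, Oxbury and Pauly found a quartic singular along $SU_C(2)$, and conjectured that it has no other singular point [OP].

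Benedetti, Bolognesi, Faenzi and Manivel [BBFM] study such Coble type hypersurfaces through graded Lie algebras. Apart from hyperelliptic curves, their examples stop in genus four. This leaves two questions: what are the equations in arbitrary genus, and does the Coble phenomenon persist?

**Theorem A.** *Let $\deg\Lambda$ be odd. For every $C$, the section ring of the ample generator of $\operatorname{Pic}SU_C(2,\Lambda)$ is Koszul. In particular, the ideal of $SU_C(2,\Lambda)$ in the corresponding projective space is generated by quadrics.*

**Theorem B.** *For every $C$, the section ring of the ample generator of $\operatorname{Pic}SU_C(2)$ has generators of degree at most two and relations of degree at most four. If $C$ has no vanishing theta-null, the ideal $I$ of $SU_C(2)\subset|2\Theta|=\mathbb P^{2^g-1}$ is generated by cubics and quartics.*

To write these equations, choose a period matrix $\tau$ of the Jacobian $J$. Let $\theta_m$, for $m=(m',m'')\in\{0,1\}^{2g}$, be the theta functions with half-integer characteristics, and put $\theta=\theta_0$. Let $X_\sigma$, $\sigma\in\mathbb F_2^g$, be the coordinates on $|2\Theta|$ that restrict to $\theta_{(\sigma,0)}(2u,2\tau)$ on the Kummer variety. Set
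$$q_m=\sum_\sigma(-1)^{\sigma\cdot m''}X_\sigma X_{\sigma+m'},\qquad Q_a=\sum_{m\text{ even}}\frac{\theta_m(2a)}{\theta_m(0)}\,q_m^2 .$$
The quartic $Q_a$ is Heisenberg invariant. Up to a scalar it depends only on $a\in J$.

**Theorem C.** *Let $C$ be a general curve of genus $g\ge3$.*

1. *The ideal $I$ is generated by the $Q_a$ with $\theta(a)=0$, together with the partial derivatives of those among them for which $2a\in C-C$.*
2. *If $g\ge4$, these cubics generate $I$ in all degrees at least five. Hence, as schemes,*
$$SU_C(2)=\bigcap_{\theta(a)=0,\ 2a\in C-C}\operatorname{Sing}(Q_a).$$

The Verlinde formula and [OP, Proposition 3.2] then give the following dimensions.

| $g$ | Ambient space | Cubics in $I$ | Span of the quartics in (2) |
|---|---|---|---|
| 4 | $\mathbb P^{15}$ | 16 | 1 |
| 5 | $\mathbb P^{31}$ | 384 | 12 |
| 6 | $\mathbb P^{63}$ | 5760 | 90 |

The proofs proceed as follows.

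- We compute level one theta functions with insertions, and split the tensor product of two such spaces into line bundles (§3).
- We filter the diagonal of the moduli stack. This bounds the Tor groups of the section ring by cohomology groups on products of symmetric powers of $C$ (§4).
- We show that these groups vanish in the required range, by studying canonical divisors with few points of odd multiplicity (§5).
- We turn the surviving terms into equations, and find a syzygy that eliminates the quartics as soon as $g\geq4$ (§6).

*Relation to previous work.* Beauville [B] described the section ring in degrees one and two. For non-hyperelliptic curves, the map to $|2\Theta|$ is an embedding by [BV, vGI]. Van Geemen and Previato [vGP] proved normality in degree four when no theta-null vanishes. The expectation that quartics suffice in every genus is usually attributed to them.

For a *general* curve, Abe [A] proved projective normality. Manon obtained the degree bounds of Theorem B [M2] and the Koszul property for squares of line bundles on parabolic moduli [M1]. These arguments use degeneration and give no information on a prescribed curve. The point of Theorems A and B is to control the relations on every curve. Theorem C(2) extends to all genera, and proves for general curves, the description as a singular locus conjectured in [OP].

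The filtration of §4 is a global form of the Peter–Weyl filtration for current groups of Feigin, Khoroshkin and Makedonskyi [FKM]. The bundles that occur in it are used by Tevelev–Torres [TT] and Xu [X] for semiorthogonal decompositions. The use of symmetric sections with conditions along diagonals is inspired by Feigin and Stoyanovsky [FS].

## 2. Preliminaries

Let $K$ be the canonical bundle of $C$, and put $\lambda(\cdot)=\det R\Gamma(C,\cdot)$. Let $\mathcal B=\mathcal B_\Lambda$ be the stack of all rank two bundles $E$ with an isomorphism $\det E\simeq\Lambda$. Put
$$\mathcal L=\lambda(E)^{-1},\qquad R=\bigoplus_{k\geq 0} R_k,\qquad R_k=H^0(\mathcal B,\mathcal L^k).$$
We use the following known facts.

**(F1)** [DN, T] For $k\ge0$, $\mathcal L^k$ has no higher cohomology. If $\deg\Lambda$ is even, $R$ is the section ring of the ample generator on $SU_C(2,\Lambda)$. If $\deg\Lambda$ is odd, $R_k=0$ for odd $k$, and $R$ is that section ring with degrees doubled.

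**(F2)** [B] If $\deg\Lambda=2e$, restriction to the bundles $\xi\oplus\Lambda\xi^{-1}$ identifies $R_1$ with the space of second order theta functions on $\operatorname{Pic}^eC$. If moreover no theta-null vanishes, then $\operatorname{Sym}^2R_1\simeq R_2$.

**(F3)** [T; TW, §1; HL] Call $\max_{L\subset E}(2\deg L-\deg E)$ the instability of $E$. Consider the stratum of $\mathcal B^k$ where $r$ specified bundles have instability $d>0$ and the others have smaller instability. At points where these $r$ bundles split, let $\mathbb G_m$ act with weight $1$ on their destabilizing subbundles and $-1$ on the quotients. A perfect complex whose weights at these points are less than $2r(d+g-1)$ has no local cohomology along the stratum.

By (F3), the cohomology of $\mathcal L^{\boxtimes k}$ twisted by a bundle with bounded weights can be computed on an open substack of finite type. We may therefore use base change and the Künneth formula for such bundles.

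**(F4)** No translate of the theta divisor contains a coset of $J[2]$, because the $\theta_m$ have no common zero.

Let $C_n$ be the $n$-th symmetric power of $C$, and let $\delta$ be the divisor class whose pull-back to $C^n$ is the big diagonal. The non-reduced divisors form a hypersurface of class $2\delta$. For a bundle $E$ on $C$, let $E^{(n)}$ and $E^{\{n\}}$ be the invariant and anti-invariant parts of the direct image of $E^{\boxtimes n}$. They are vector bundles on $C_n$, and
$$R\Gamma(E^{(n)})=\operatorname{Sym}^nR\Gamma(E),\qquad R\Gamma(E^{\{n\}})=\wedge^nR\Gamma(E).$$
For a line bundle $N$ we have $N^{\{n\}}=N^{(n)}(-\delta)$, with fiber $\det H^0(N|_z)$ at $z$.

## 3. Theta functions of level one

### 3.1. Hecke transforms

For $(z,w)\in C_n\times C_m$, put
$$\mathbb V(z,w)=R\Gamma\big(\mathcal B,\ \mathcal L\otimes E^{\{n\}}_z\otimes E^{\{m\}}_w\big).$$
We regard $\mathbb V$ as a complex on $C_n\times C_m$, and write $\mathbb V(z)=\mathbb V(z,0)$.

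**Proposition 3.1.** *After pull-back to $C^{n+m}$, we have $\mathbb V(z,w)\simeq R\Gamma(\mathcal B_{\Lambda(-z-w)},\mathcal L)$. Thus $\mathbb V$ is a vector bundle of rank $2^g$ if $n+m\equiv\deg\Lambda\pmod 2$, and is zero otherwise.*

*Proof.* Consider the stack of inclusions $E'\subset E$ whose quotient $\mathcal Q$ has length one at a variable point $x$. The projections $p$ and $q$, to $E$ and to $E'$, are $\mathbb P^1$-bundles. The line bundle $\mathcal Q$ has degree $1$ on the fibers of $p$ and $-1$ on those of $q$, and $\mathcal L_{E'}=\mathcal L_E\otimes\mathcal Q$. We claim that, in families,
$$Rp_*\big(\mathcal Q\otimes E'^{\{n-1\}}_z\big)=E^{\{n\}}_{x+z},\qquad Rq_*E^{\{m\}}_w=E'^{\{m\}}_w. \tag{1}$$

Take an affine open $U\subset C$ containing the points involved. On a fiber of $p$, the sheaf $\Gamma(U,E')$ is the kernel of $\Gamma(U,E)\otimes\mathcal O\to\mathcal O(1)$. It is therefore the sum of a trivial sheaf and one copy of $\mathcal O(-1)$. Its $m$-th exterior power surjects onto $E'^{\{m\}}_w$, so all the summands of the latter have degree at least $-1$. The same applies to $E^{\{m\}}_w$ on a fiber of $q$, using $E\subset E'(x)$.

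Both direct images in (1) are thus vector bundles, and it suffices to check (1) in codimension one. This is immediate where $x$ is distinct from the other points.

Near a simple collision $x=y$, both sides of the first formula consist of the sections of $E\boxtimes E$ that are skew on the diagonal, tensored with the remaining factors. For the second formula, the cokernel of $E'_y\to E_y$ is $\mathcal Q|_{x=y}$, which is killed by $Rq_*$.

By (1) and the projection formula, we may remove a point $x$ from $z$ while replacing $\Lambda$ with $\Lambda(-x)$. We repeat this for all the points of $z$ and $w$, and apply (F1) and (F2). ∎

### 3.2. A splitting into line bundles

**Proposition 3.2.** *Fix effective divisors $w,w'$ whose degrees are congruent to $n+\deg\Lambda$ modulo two. As $z$ varies in $C_n$,*
$$\mathbb V(w,z)\otimes\mathbb V(z,w')\simeq\bigoplus_{N^2\simeq K(w+w')}(\Lambda N^{-1})^{\{n\}}.$$

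*Proof.* We work first on $C^n$. Put
$$\Lambda_1=\Lambda(-w-z),\quad \Lambda_2=\Lambda(-z-w'),\quad B=KN^{-1}(w),\quad A=B\Lambda_2^{-1},$$
so that $AB\Lambda_1=K$. Let $\xi_i$ run over the line bundles of degree $\frac12\deg\Lambda_i$. Up to constant lines, the Deligne pairing satisfies $\lambda(LM)=\lambda(L)\lambda(M)\langle L,M\rangle$ and $\lambda(L^{-1})=\lambda(L)\langle K,L\rangle$. Its bilinearity gives
$$\lambda(\xi_1\xi_2A)\,\lambda(\xi_1\xi_2^{-1}B)\,\lambda(\Lambda_1)\,\lambda(\Lambda_2)\simeq\lambda(A)\,\lambda(B)\prod_{i=1}^2\lambda(\xi_i)\,\lambda(\Lambda_i\xi_i^{-1}).$$

Both $\xi_1\xi_2A$ and $\xi_1\xi_2^{-1}B$ have degree $g-1$. By (F2) and Proposition 3.1, the product of their theta functions defines a map
$$\lambda(A)\lambda(B)\lambda(\Lambda_1)^{-1}\lambda(\Lambda_2)^{-1}\longrightarrow\mathbb V(w,z)\otimes\mathbb V(z,w').\tag{2}$$
By the addition formula for theta functions, these $4^g$ products form a basis of every fiber.

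Now $B$ is constant, and $\lambda(A)=\lambda(N\Lambda(-w-w'-z))$ by Serre duality. For constant $M$, $\lambda(M(-z))$ is the pull-back of $(M^{\{n\}})^{-1}$. Hence the source of (2) is the pull-back of $(\Lambda N^{-1})^{\{n\}}$.

For $n>0$ these line bundles are numerically equivalent and pairwise non-isomorphic. The decomposition is therefore invariant under permutations, and descends to $C_n$. We conclude by the injectivity of $\operatorname{Pic}C_n\to\operatorname{Pic}C^n$. ∎

## 4. A filtration of the diagonal

### 4.1. The graded pieces

Let $E,F$ be the two universal bundles on $\mathcal B^2\times C$. Put
$$H=\mathcal Hom(E,F),\qquad \mathcal G_n=\big(E^{\{n\}}\otimes(F^\vee)^{\{n\}}\big)^\vee.$$
Contraction defines a map $j:H^{(n)}\to\mathcal G_n$. Let $\Delta:\mathcal B\to\mathcal B^2$ be the diagonal.

**Proposition 4.1.** *There are perfect complexes $\mathcal A_n$ on $\mathcal B^2$ and maps $\mathcal A_{n-2}\to\mathcal A_n$, with $\mathcal A_{-1}=0$ and $\mathcal A_0=\mathcal O$, such that:*

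1. *$\Delta_*\mathcal O=\varinjlim\mathcal A_{2n}\oplus\varinjlim\mathcal A_{2n+1}$;*
2. *$\mathcal A_n$ is a finite extension of shifts of the complexes $\operatorname{Sym}^a(R\Gamma(H)^\vee)$;*
3. *the cone of $\mathcal A_{n-2}\to\mathcal A_n$ is $R\Gamma(C_n,\mathcal G_n(-2\delta))^\vee$.*

*Proof.* The derived schemes of sections [TV] of $H$ and of $\mathcal O_C$ have function algebras
$$\mathcal S=\operatorname{Sym}(R\Gamma(H)^\vee),\qquad \mathcal D=\operatorname{Sym}(R\Gamma(\mathcal O_C)^\vee)=\mathbb C[\hbar]\otimes\operatorname{Sym}(H^0(K)[1]).$$
The determinant gives a map $\mathcal D\to\mathcal S$. It is graded if the generators of $\mathcal D$ have weight two.

Taking sections commutes with derived fiber products. Hence the fiber over the section $1$ is the derived scheme of isomorphisms $E\to F$ of determinant one. This is $\Delta$, since on a curve the derived stack of bundles is smooth and coincides with $\mathcal B$.

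Put $\mathcal A=\mathcal S\otimes^L_{\mathcal D}\mathbb C[\hbar]=\bigoplus\mathcal A_n$, with transition maps given by $\hbar$. Then $\Delta_*\mathcal O$ is the cone of $\hbar-1$, which proves (1). The Koszul resolution proves (2).

The cone in (3) is the weight $n$ part of $\mathcal S\otimes^L_{\mathcal D}\mathbb C$. We compute it by the bar construction, using
$$\mathcal S_a^\vee=R\Gamma(H^{(a)}),\qquad \mathcal D_{2b}^\vee=R\Gamma(\mathcal O_{C_b}).$$
Its dual is the hypercohomology of the following complex on $C_n$:
$$H^{(n)}\to\bigoplus_{a+2b=n}H^{(a)}\boxtimes\mathcal O_{C_b}\to\bigoplus_{a+2b+2b'=n}H^{(a)}\boxtimes\mathcal O_{C_b}\boxtimes\mathcal O_{C_{b'}}\to\cdots\tag{3}$$
Here $b,b',\ldots\ge1$, and the sheaves are pushed forward by $(z,y,y',\ldots)\mapsto z+2y+2y'+\cdots$. The differentials are built from two operations: pull-back by addition of divisors, and restriction to double points followed by the polarized determinant.

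We claim that (3) is exact in positive degrees. This is analytically local, so we may assume that $C=\mathbb A^1$ and that $E,F$ are trivial. The graded dual of (3) is then a bar complex. Its module is the polynomial ring in the coefficients of four power series $a(t),b(t),c(t),d(t)$, acted on by the coefficients of $ad-bc$.

Give $a_i,d_i$ weight $i^2$, give $b_i$ weight $(i+\frac12)^2$, and give $c_i$ weight $(i-\frac12)^2$. The coefficients of $ad-bc$ have lowest terms $a_id_i$ and $-b_ic_{i+1}$, which are pairwise coprime. They therefore form a regular sequence, the module is free, and the claim follows.

It remains to identify the kernel $\mathcal K$ of the first map in (3). It is the kernel of the component $b=1$, whose target is pure of codimension one. So $\mathcal K$ is reflexive.

Near a simple collision, with $t=z_1-z_2$, we have $E^{\{2\}}=\wedge^2E\oplus t\operatorname{Sym}^2E$. In the resulting bases, $j$ is the identity on $\wedge^2E^\vee\otimes\wedge^2F$, which is the summand detected by the determinant. It is multiplication by $t^2$ on the other summands. Hence $j$ identifies $\mathcal K$ with $\mathcal G_n(-2\delta)$ in codimension one, and therefore everywhere. ∎

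### 4.2. The bar complex

Call a sequence of non-negative integers $\mathbf n=(n_0,\ldots,n_k)$ *admissible* if
$$n_0=n_k=0,\qquad n_{i-1}+n_i\equiv\deg\Lambda\pmod2\quad(1\le i\le k).$$
Call it *positive* if moreover $n_1,\ldots,n_{k-1}>0$. On $C_{\mathbf n}=\prod C_{n_i}$, with points $(z_i)$, define the vector bundles
$$\mathcal V_{\mathbf n}=\bigotimes_{i=1}^k\mathbb V(z_{i-1},z_i)^\vee\otimes\bigotimes_{i=1}^{k-1}\Lambda^{(n_i)},\qquad \mathcal W_{\mathbf n}=\mathcal V_{\mathbf n}\Big(-2\sum\delta_i\Big).$$
By Proposition 3.2, when all the variables except $z_i$ are fixed,
$$\mathcal W_{\mathbf n}\text{ is a direct sum of bundles }N^{\{n_i\}}\text{ with }N^2=K(z_{i-1}+z_{i+1}).\tag{4}$$

**Proposition 4.2.** *The space $R_k$ is the cohomology of a complex with an increasing exhaustive filtration, whose graded pieces are the $R\Gamma(\mathcal W_{\mathbf n})^*$ for admissible $\mathbf n$. If $H^{p-1}(\mathcal W_{\mathbf n})=0$ for all positive $\mathbf n$, then $\operatorname{Tor}^R_p(\mathbb C,\mathbb C)_k=0$.*

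*Proof.* On $\mathcal B^k$, let $\mathcal A_{\mathbf n}$ be the tensor product of the $\mathcal A_{n_i}(E_i,E_{i+1})$. Let $\mathcal U\subset\mathcal B$ be the open substack of instability at most $2g-2$. We first show that $\mathcal L^{\boxtimes k}\otimes\mathcal A_{\mathbf n}$ has the same cohomology on $\mathcal B^k$ and on $\mathcal U^k$, for every $\mathbf n$.

Consider a stratum as in (F3). The negative weight part of $H_i=\mathcal Hom(E_i,E_{i+1})$ has no sections, because $d$ is the largest instability. So positive weights in $\operatorname{Sym}(R\Gamma(H_i)^\vee)$ come only from the exterior algebra of $H^1(H_i)^*$.

By Riemann–Roch, these weights are at most $d+2g-2$ if exactly one of $E_i,E_{i+1}$ has instability $d$. They are at most $2(d+g-1)$ if both do. The weight of $\mathcal L^{\boxtimes k}$ is $-rd$. The total weight is therefore at most $r(d+4g-4)$, which is less than $2r(d+g-1)$ when $d>2g-2$. Thus (F3) applies.

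On the finite type stack $\mathcal U^k$, cohomology commutes with filtered colimits. The tensor product of the $k-1$ copies of $\Delta_*\mathcal O$ is the structure sheaf of the small diagonal, whose twist by $\mathcal L^{\boxtimes k}$ has cohomology $R_k$. Propositions 3.1 and 4.1, with Serre duality on $C_{\mathbf n}$, now give the first assertion.

For the second, replace each $\Delta_*\mathcal O$ with the cone of $\mathcal O\to\Delta_*\mathcal O$. This retains exactly the positive sequences. Expanding the cones and using (F1), we obtain the weight $k$ part of the reduced bar complex of $R$. Its term $\bigoplus R_{k_1}\otimes\cdots\otimes R_{k_p}$ sits in degree $1-p$. ∎

## 5. Critical divisors and the degrees of the equations

### 5.1. A vanishing criterion

Call an effective divisor $z$ of even degree *critical* if $z+2D\in|K|$ for some $D\ge0$. Equivalently, $h^1(N)>0$ for some square root $N$ of $K(z)$. If $z+2y$ is critical, so is $z$.

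**Lemma 5.1.** *Fix $w\ge0$ with $\deg w+m$ even. The locus $Z_m$ of those $z\in C_m$ for which $w+z$ is critical has codimension at least $m/2$.*

*Proof.* For $m\ge1$, the square roots of $K(w+z)$ form a connected étale cover of $C_m$. If $Z_m=C_m$, all of them have $h^1>0$. They have degree at least $g$, so this contradicts (F4). This settles the cases $m\le2$.

Let $m\ge3$ and $c=\lceil m/2\rceil-1$. Suppose that $Z_m$ contains a subvariety $Y$ of codimension $c$ in $C_m$. Consider
$$\iota:C_{m-2}\times C\to C_m,\qquad (z,y)\mapsto z+2y.$$
We have $\iota^{-1}Y\subset Z_{m-2}\times C$, which has codimension at least $c$ by induction. So the class $\iota^*[Y]$ is pulled back from $C_{m-2}$.

By Macdonald [Mac], $H^*(C_m,\mathbb Q)$ is generated by $H^1(C)\oplus H^2(C)$, freely as a graded commutative algebra in degrees at most $m$. On generators, $\iota^*\alpha=\alpha\otimes1+2(1\otimes\alpha)$.

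Write $[Y]$ as a polynomial in these generators. The $H^1(C)$-component of $\iota^*[Y]$ is zero, so the derivatives of this polynomial in the odd generators vanish in $H^{2c-1}(C_{m-2})$. Since $2c-1\le m-2$, they vanish identically. Thus $[Y]$ is a multiple of the $c$-th power of the even generator. The $H^2(C)$-component then shows that $[Y]=0$, which is impossible. ∎

Call an index $i$ *concave* if $0<i<k$ and $2n_i>n_{i-1}+n_{i+1}$.

**Lemma 5.2.** *Let $P$ be a set of pairwise non-adjacent concave indices. Let $Z\subset\prod_{j\notin P}C_{n_j}$ be the locus where $z_{i-1}+z_{i+1}$ is critical for all $i\in P$. Then $H^q(\mathcal W_{\mathbf n})=0$ for $q<\operatorname{codim}Z$.*

*Proof.* Let $\pi$ forget the variables indexed by $P$. On its fibers, $\mathcal W_{\mathbf n}$ is a sum of external products of the bundles in (4). If $z_{i-1}+z_{i+1}$ is not critical, then $R\Gamma(N)$ is a vector space of dimension $(n_{i-1}+n_{i+1})/2<n_i$. So $N^{\{n_i\}}$ is acyclic.

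Hence $R\pi_*\mathcal W_{\mathbf n}$ is supported on $Z$, and equals its local cohomology along $Z$. Locally it is a complex of vector bundles in non-negative degrees on a smooth variety. It therefore has no cohomology below $\operatorname{codim}Z$. ∎

### 5.2. Odd determinant

*Proof of Theorem A.* Degrees in $R$ are doubled. By Proposition 4.2, it suffices to show that $H^q(\mathcal W_{\mathbf n})=0$ for positive $\mathbf n$ and $q<k/2-1$.

Consecutive terms of $\mathbf n$ have different parities, so they are distinct. Let $P$ be the set of local maxima, and divide it into maximal progressions $i,i+2,\ldots,i+2r-2$. Different progressions impose conditions on disjoint sets of variables.

For one progression, put $m_j=n_{i+2j-1}$ for $0\le j\le r$. These numbers have the same parity, and they are positive for $0<j<r$. Applying Lemma 5.1 successively, we see that the progression contributes a codimension
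$$c\ \ge\ \frac{m_0+m_1}2+\sum_{j=2}^r\Big\lceil\frac{m_j}2\Big\rceil\ \ge\ \frac{m_0+m_r}2+r-1 .$$

The ascent ending at $i$ has length at most $m_0$, or $m_0+1$ if it starts at the index $0$. Likewise the final descent has length at most $m_r$, or $m_r+1$ if it ends at $k$. So the interval from the start of this ascent to the end of this descent has length at most $2c$, plus one for each of $0,k$ that it contains.

These intervals cover $[0,k]$. Therefore $k\le2\operatorname{codim}Z+2$, and Lemma 5.2 concludes the proof. ∎

### 5.3. Trivial determinant

*Proof of Theorem B.* Now all the $n_i$ are even. A positive sequence has a concave index. By Lemmas 5.1 and 5.2, each concave index $i$ gives
$$H^q(\mathcal W_{\mathbf n})=0\quad\text{for }q<(n_{i-1}+n_{i+1})/2 .$$
In particular $H^0(\mathcal W_{\mathbf n})=0$ when $k\ge3$.

Suppose that $k\ge5$ and $H^1(\mathcal W_{\mathbf n})\ne0$. Then every concave index satisfies $n_{i-1}+n_{i+1}=2$, so it is $1$ or $k-1$.

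If both are concave, they impose conditions on the distinct variables $z_2$ and $z_{k-2}$. Then $\operatorname{codim}Z\ge2$, a contradiction. If only one is concave, say $1$, then $n_2=2$ and the sequence is convex on $[1,k]$. Since $n_k=0$ and $n_{k-1}\ge2$, this gives $n_2\ge2(k-2)$, again a contradiction.

By Proposition 4.2, $\operatorname{Tor}_1^R(\mathbb C,\mathbb C)$ lies in degrees at most two and $\operatorname{Tor}_2^R(\mathbb C,\mathbb C)$ in degrees at most four. This is the first assertion. The second follows from (F2). ∎

## 6. Coble quartics and their equations

In this section $\Lambda=\mathcal O_C$, $V=R_1$, and $C$ is general of genus $g\ge3$. We write $v$ for a variable point of $V^*$.

### 6.1. The critical curve

Let $\Sigma$ be the surface of pairs $(w,N)$ with $w=x+y\in C_2$ and $N^2\simeq K(w)$. We often denote such a pair by $N$. Let $\Gamma\subset\Sigma$ be the reduced locus where $h^1(N)>0$. At its points, $N=K(-D)$ with $2D+x+y\in|K|$.

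Let $\Sigma'$ and $\Gamma'$ be obtained by ordering $x$ and $y$. Let $\kappa_0$ be the theta characteristic corresponding to $\theta$. On $\Sigma'$, put $a=N(-x)\kappa_0^{-1}\in J$, so that $2a=y-x$.

Over the diagonal of $C^2$ lie the curves $N=\kappa(x)$, one for each theta characteristic $\kappa$. Let $\Delta_{\rm odd}$ be the union of those with $\kappa$ odd. The following lemma, proved in the Appendix, is where the generality of $C$ enters.

**Lemma 6.1.**

1. *Theta characteristics have $h^0\le1$, and $h^0(N)=2$ on $\Gamma$.*
2. *$\Gamma$ is a curve. Near a general point of each component, $R\Gamma(N)\simeq[\mathcal O^2\xrightarrow{(0,f)}\mathcal O]$, where $f$ is a reduced equation of $\Gamma$.*
3. *The divisor of $\theta(a)$ on $\Sigma'$ is $2\Gamma'+\Delta_{\rm odd}$.*
4. *The map $\Gamma\to C_2$ is injective outside a finite set.*
5. *For every $w\in C_2$, some $N'\in\Gamma$ satisfies $h^0(N'(-w))=0$.*
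6. *Given components $\Gamma_1,\Gamma_2$ of $\Gamma$, there are $(w,N)\in\Gamma_1$ and $N'\in\Gamma_2$ with $h^0(N'(-w))=0$.*

### 6.2. Compatible systems

We now omit $n_0$ and $n_k$ from the notation. Restriction to the diagonal gives a map $E^{\{2\}}_{2y}\to\wedge^2E_y=\mathbb C$. It induces *wedge maps* $\mathbb V(2y,w)\to\mathbb V(w)$.

A *compatible system* is a family of sections $u_{\mathbf n}\in H^0(\mathcal V_{\mathbf n})$, indexed by $\mathbf n\in\{0,2\}^{k-1}$, with the following property. Setting $z_i=2y$ in $u_{\mathbf n}$ gives the section with $n_i$ replaced by $0$, composed with the wedge maps.

**Proposition 6.2.** *$R_k^*$ is the space of compatible systems. The component $u_{0\ldots0}$ is the image in $(V^*)^{\otimes k}$. A component with $n_i=0$ is obtained from the image in $R_i^*\otimes R_{k-i}^*$.*

*Proof.* Suppose that an admissible $\mathbf n$ has an entry at least four. Let $i$ be the first index where the maximum is attained. It is concave. If $n_{i-1}+n_{i+1}\ge4$, Lemmas 5.1 and 5.2 give $H^{\le1}(\mathcal W_{\mathbf n})=0$. Otherwise every $N$ in (4) has $h^0(N)\le2$. Then $\wedge^{n_i}R\Gamma(N)$ lies in degrees at least two, and the same vanishing holds.

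By Proposition 4.2 we obtain $R_k=H^0(\mathcal L^{\boxtimes k}\otimes\mathcal A_{2\ldots2})$.

By construction, $\mathcal A_2^\vee$ is the homotopy fiber product of $R\Gamma(H^{(2)})$ and $\mathbb C$ over $R\Gamma(\mathcal O_C)$. The local description of $j$ rewrites it as
$$\mathcal A_2^\vee=R\Gamma(C_2,\mathcal G_2)\times_{R\Gamma(C,\,\mathcal G_2|_C)}\mathbb C .$$
Here $C\subset C_2$ is the diagonal, and $\mathbb C$ maps to the product of the two wedge maps.

Take the tensor product of $k-1$ such diagrams and pass to cohomology on $\mathcal B^k$, as in Proposition 4.2. This expresses $R_k^*$ as $H^0$ of a homotopy limit whose terms are the $R\Gamma$ of the bundles $\mathcal V_{\mathbf n}$ and of their restrictions to diagonals. These terms lie in non-negative degrees. So $H^0$ is the ordinary limit of their $H^0$'s, which is the space of compatible systems.

Evaluation at a bundle $E$ corresponds to evaluating at $(E,\ldots,E)$ and contracting with the identity of $E$. These evaluations span $R_k^*$, which proves the last two assertions. ∎

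From now on, we view $u_{\mathbf n}$ as a section with coefficients in $R_k$.

### 6.3. Explicit formulas

By Proposition 3.1, tensoring with a square root $\mu$ of $\mathcal O(z+w)$ identifies $\mathbb V(z,w)$ with $V$, up to a scalar. For $y\notin w$, the wedge map is evaluation at the Hecke transform $E(-y)$. It is therefore a non-zero scalar if we use the square roots $\mu(y)$ and $\mu$.

Use square roots $\mu_1,\mu_2$ for the two factors in (2), and define a theta characteristic $\kappa$ by $N=\kappa\mu_1\mu_2(-z)$. Let $m$ be the corresponding characteristic. The summand indexed by $N$ is then spanned by
$$\theta_m(u_1+u_2)\,\theta_m(u_1-u_2)=\pm\sum_\sigma(-1)^{\sigma\cdot m''}X_\sigma\otimes X_{\sigma+m'}.\tag{5}$$
We also denote this matrix by $q_m$. It is skew for odd $m$, and $q_0$ is the identity. These matrices are mutually orthogonal, so they also span the dual summands.

Let $w$ have degree $0$ or $2$, and let $N^2=K(w)$. Choose generators $\beta_N$ of the summands of $\mathbb V(w)\otimes V$, and view them as maps $V^*\to\mathbb V(w)$. On $C_2$ we have
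$$\mathbb V(w,z)^*\otimes\mathbb V(z)^*=\bigoplus_N N^{(2)}(\delta).$$
Through the wedge maps, the basis dual to $(\beta_N)$ gives a non-zero section $\epsilon_N$ of each summand over the diagonal. When $\wedge^2R\Gamma(N)=0$, the section $\epsilon_N$ has a unique extension $S_N(z)$ to $C_2$.

For $w=0$ and $\kappa$ even, $S_\kappa$ is the Szegő kernel, whose divisor is $\theta_\kappa(x-y)=0$. For odd $\kappa$ we have $\wedge^2H^0(\kappa)=0$, so extensions are still unique when they exist. Starting from $u_0=v\otimes v$, uniqueness gives
$$u_2(w)=\Omega_w:=\sum_{\kappa\text{ even}}q_\kappa(v)\,S_\kappa(w).$$
This is a symmetric bilinear form on $\mathbb V(w)$, quadratic in $v$. Put
$$G_N=\Omega_w(\,\cdot\,,\beta_Nv),\qquad Q_N=\Omega_w(\beta_Nv,\beta_Nv).$$
For non-critical $w$, uniqueness also gives
$$u_{22}(w,z)=\sum_NG_N\otimes S_N(z),\tag{6}$$
$$u_{222}(z,w,z')=\sum_{N,N'}\Omega_w(\beta_Nv,\beta_{N'}v)\,S_N(z)\otimes S_{N'}(z'),\tag{7}$$
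where the sums run over the square roots of $K(w)$.

**Lemma 6.3.** *Up to non-zero scalars, $Q_N$ is $Q_a$ and $G_N$ is its gradient. Moreover, $Q_a\in I$ whenever $\theta(a)=0$.*

*Proof.* Use $\mu=N\kappa_0^{-1}$. Then $\beta_N$ is the identity and $\Omega_w=\sum c_m\,q_m(v)\,q_m$. The ratio $c_m/c_0$ is a rational function on the connected surface $\Sigma'$. It has the same divisor as $\theta_m(2a)/\theta(2a)$.

At $x=y$ and $N=\kappa_0(x)$ we have $\Omega_w=v\otimes v=2^{-g}\sum q_m(v)\,q_m$, so all the $c_m$ are equal there. This determines the constants and proves the first assertion.

For fixed $a$, the theta function of $E\otimes F\otimes\kappa_0a$ belongs to $R_2\otimes R_2$. On split bundles, Riemann's quartic relation identifies it with
$$2^{-g}\sum_{m\text{ even}}\frac{\theta_m(2a)}{\theta_m(0)}\,q_m(E)\,q_m(F).$$
Restriction to split bundles is injective on $R_2$, since the basis element $q_m$ restricts to $\theta_m(0)\theta_m(2u)$. So the identity holds for all $E,F$. For $E=F$, the bundle has $\kappa_0a$ as a summand, and its theta function vanishes when $\theta(a)=0$. ∎

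Let $e$ denote a local equation of the diagonal in $C_2$.

**Lemma 6.4.** *The section $S_N$ has a simple pole along every component of $\Gamma\times C_2$. Write $fS_N(z)|_\Gamma=e(z)\,p_N(z)$. For $N$ general in any component of $\Gamma$, we have $p_N(z)\ne0$ if and only if $h^0(N(-z))=0$.*

*Proof.* Near a general point of $\Gamma$, the obstruction to extending $\epsilon_N$ lies in $H^1(\wedge^2R\Gamma(N))$. By Lemma 6.1(2) this module is $\mathcal O/f$. So $fS_N$ is regular, and its restriction to $\Gamma$ vanishes on the diagonal.

Suppose that $S_N$ were regular at some $N\in\Gamma$. Pulling back to $C^2$ and fixing a general point $y$, we would get a section of $N(y)$ not vanishing at $y$. But $h^1(N)>0$ implies $h^0(N(y))=h^0(N)$.

So $p_N$ is generically a generator of $\wedge^2H^0(N)$, and its zero locus is as stated. ∎

*Proof of Theorem C(1).* The section (6) is regular when its coefficients are taken in $R_3$. By Lemma 6.4, the components of $G_N$ therefore lie in $I$ for $N\in\Gamma$. On $\Delta_{\rm odd}$ we have $Q_N=0$, since $\Omega_w=v\otimes v$ and $\beta_N$ is skew. By Lemmas 6.1(3) and 6.3, all the proposed generators lie in $I$.

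By Theorem B, it remains to consider degrees $k=3,4$. Let $\varphi$ be a linear form on $\operatorname{Sym}^kV$ that kills the ideal they generate. By Proposition 6.2, we must extend $\varphi$ to a compatible system.

For $k=3$, the components with a zero entry are obtained by applying $\varphi$ to products of $v$ and $\Omega$. Define $u_{22}$ by applying $\varphi$ to (6). It is regular, since $\varphi(G_N)$ vanishes on $\Gamma$. It is compatible along $z=2y$ by construction. A general divisor $w=2y$ is not critical, so compatibility in $w$ follows from the uniqueness of the extension in $z$. Hence the cubics span $I_3$.

For $k=4$, the components with a zero entry are defined because $\varphi$ kills $V\cdot I_3$. Define $u_{222}$ by applying $\varphi$ to (7). By Lemma 6.1(4), a term with $N\ne N'$ has at most simple poles. They are cancelled because $\varphi$ kills $V\cdot I_3$. The terms with $N=N'$ are regular provided that
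$$f^2\text{ divides }\varphi(Q_N).\tag{8}$$
This holds by Lemma 6.1(3), since $\varphi(Q_a)$ vanishes on the theta divisor. Compatibility follows as before. ∎

### 6.4. The singular scheme

*Proof of Theorem C(2).* We work modulo the ideal generated by $I_3$. Then $Q_N$ vanishes on $\Gamma$. It also vanishes on the odd curves over the diagonal, which are the only such curves meeting $\Gamma$. Put
$$\rho(N)=\frac{Q_N}{f\cdot e(w)}\Big|_\Gamma .$$
This is a section of a line bundle $\mathcal M$ on $\Gamma$, with coefficients in $\operatorname{Sym}^4V/(V\cdot I_3)$. A linear form that kills its values satisfies (8), so it kills $I_4$. It therefore suffices to prove that $\ell\rho=0$ for every $\ell\in V$.

*Step 1: a syzygy.* Take $(w,N)$ and $(w',N')$ general in any two components of $\Gamma$. Contract the two outer factors of $u_{22}(w,w')$ with $\beta_Nv$ and $\beta_{N'}v$.

In (6), a term indexed by $N''\ne N$ has no pole at $w$. Its coefficient becomes $G_N(\beta_{N''}v)$, which is zero modulo the cubics. Only the term indexed by $N$ survives.

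The same holds for the formula obtained from (6) by exchanging $w$ and $w'$. Use the square roots $N\kappa_0^{-1}$, $N'\kappa_0^{-1}$ and their product. By (5), all the matrices in the two surviving terms are then scalar. Comparing these terms and cancelling $e(w)e(w')$, we obtain
$$\ell\,\rho(N)\,p_N(w')=\ell\,\rho(N')\,p_{N'}(w)\qquad(\ell\in V),\tag{9}$$
up to a unit depending on the local trivializations. By continuity, (9) holds on all of $\Gamma\times\Gamma$.

*Step 2: the degree of $\mathcal M$.* Let $h$ be the class of $\theta(a)=0$ on $\Sigma'$. By Lemmas 6.3 and 6.1(3), the pull-back of $\mathcal M$ is the restriction of $4h-\Gamma'-2\Delta_{\rm odd}$ to the curve $\Gamma'\equiv\frac12(h-\Delta_{\rm odd})$.

The map $\Sigma'\to C^2$ is étale of degree $4^g$. The class $4h$ is the pull-back of that of $\theta(x-y)=0$, which has square $2g(g-1)$. The map $a$ contracts $\Delta_{\rm odd}$, which consists of $2^{g-1}(2^g-1)$ disjoint curves of square $2-2g$. Hence
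$$h^2=2^{2g-3}g(g-1),\qquad h\cdot\Delta_{\rm odd}=0,\qquad\Delta_{\rm odd}^2=-2^g(2^g-1)(g-1).$$
Therefore
$$2\deg\mathcal M=\tfrac14\big(7h^2+3\Delta_{\rm odd}^2\big)=2^{g-5}(g-1)\big((7g-24)2^g+24\big).\tag{10}$$
This is positive for $g\ge4$.

*Step 3: conclusion.* Let $\varphi$ be a linear form on the quintics modulo the ideal generated by $I_3$. By (10), the section $\varphi(\ell\rho)$ of $\mathcal M$ vanishes at some point $(w,N)$.

By Lemmas 6.1(5) and 6.4, $p_{N'}(w)\ne0$ for $N'$ general in some component $\Gamma_1$. So (9) shows that the section vanishes on $\Gamma_1$. By Lemma 6.1(6) and (9) again, it vanishes on every component. Since $\varphi$ is arbitrary, $\ell\rho=0$. ∎

*Remark.* For $g=3$ the number (10) is exactly zero. This is consistent with the Coble quartic, which lies on no cubic. For $g=4$ the Verlinde formula gives $\dim I_4=265>16\cdot16$. So the degree five in Theorem C(2) cannot be lowered.

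*Remark.* For $g\ge5$, several quartics are needed. If $SU_C(2)$ were the singular scheme of one quartic, the Hessian would be non-degenerate on the normal bundle of the stable locus. Taking first Chern classes gives $2(2^g-4)=4(2^g-3g+2)$, which fails for $g\ge5$.

## Appendix: The critical curve of a general curve

We prove Lemma 6.1, using three known results.

- By the Gieseker–Petri theorem, on a general curve $h^0(K-2D)>0$ implies $h^0(D)\le1$.
- Curves with a canonical divisor supported at $r$ points form strata of dimension $2g+r-2$; see [KZ].
- For $g\ge3$, the stratum with multiplicities $(1,1,2^{g-2})$ is connected [KZ], and its monodromy group is $\mathrm{Sp}(2g,\mathbb Z)$ [GR, Corollary 1.2].

The first result gives (1). By the second, every canonical divisor of $C$ has at least $g-1$ distinct points, with equality in finitely many cases. In particular, odd theta characteristics have reduced divisors. We write $\omega_\kappa$ for the one-form attached to an odd $\kappa$.

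*Proof of (2) and (3).* Let $x\ne y$ and $s\in H^0(N)$. The residue theorem, applied to $s^2$, shows that $s$ vanishes at $x$ if and only if it vanishes at $y$. Since $N(-x-y)=KN^{-1}$, we get $\theta(a)=0$ if and only if $N\in\Gamma$.

On the curve $N=\kappa(x)$, the function $\theta(a)$ does not vanish if $\kappa$ is even. If $\kappa$ is odd it vanishes, with normal derivative proportional to $\omega_\kappa(x)$. This derivative is zero exactly at the points of $\Gamma'$. So the divisor of $\theta(a)$ is $\Delta_{\rm odd}$ plus a divisor with support $\Gamma'$.

Thus $\Gamma$ is a curve. At a general point of any component, $x+y+D$ consists of $g$ distinct points.

A section in $H^0(N)=H^0(K-D)$ deforms to first order along $\Sigma$ if and only if the corresponding one-form vanishes at $x$ and $y$. Such sections form a line in a two-dimensional space. This gives (2). It also shows that the generator $s$ of the kernel of $(0,f)$ vanishes at $x$ along $\Gamma$.

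Locally, $\theta(a)=f\cdot s(x)$. If $f^2$ divided $s(x)$, it would divide $s(y)$ by the residue theorem. Then $s$ would define a section of $KN^{-1}$ modulo $f^2$ that is non-zero modulo $f$. This contradicts the Serre dual of (2). So $\theta(a)$ vanishes to order exactly two.

*Proof of (4).* Consider the étale cover of the stratum $(1,1,2^{g-2})$ given by the non-zero points $\eta\in J[2]$. It is connected, by the third result. If (4) failed for the general curve, the closed condition $h^0(\eta(D))>0$ would hold on a subset of full dimension, hence everywhere. This contradicts (F4).

*Proof of (5).* Let $w=x+y$. The $\omega_\kappa$ span $H^0(K)$, since $|4\Theta|$ is an immersion at the origin. So we may choose an odd $\kappa$ whose divisor $p_1+\cdots+p_{g-1}$ avoids $x$. Each $N_i=\kappa(p_i)$ lies on $\Gamma$. If $y=p_i$, then $h^0(N_i(-w))=h^0(\kappa(-x))=0$.

Otherwise $w$ avoids all the $p_i$. The planes $H^0(N_i)=H^0(K-\sum_{j\ne i}p_j)$ span $H^0(K)$. They all contain $\omega_\kappa$, which is non-zero on $w$. Since $H^0(K)$ surjects onto $K|_w$, one of these planes does too.

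*Proof of (6).* By Lemma 5.1 with $m=1$, both $x$ and $y$ move along each component of $\Gamma$. Let $t$ be a local parameter at a general point of $\Gamma_2$, and let $\omega_t$ be a one-form with divisor $2D_t+x_t+y_t$. The derivative $\dot\omega_t$ vanishes on $D_t$ but not at $x_t$. So $\omega_t$ and $\dot\omega_t$ span $H^0(N_t)$.

Let $x_0+y'$ belong to the image of $\Gamma_1$. By generality, $y'\ne x_0$ and $\omega_t(y')\not\equiv0$. If (6) fails, the Wronskian of the two functions $\omega_t(x_0)$ and $\omega_t(y')$ vanishes, so they are proportional. Hence $\omega_t(y')$ has a simple zero at $t=0$, which forces $y'=y_0$.

A general point of $C$ thus lies in exactly one divisor of the image of $\Gamma_1$. This defines a non-trivial involution of $C$, and a general curve of genus at least three has none. ∎
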